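\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{defi}{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Non-resonant grids]{Equidistribution of non-resonant grids, and Cassels' problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A diagonalizable group of rank at least two acts on an arithmetic torus bundle. Above almost every point of the base, we determine exactly which points of the fiber have an equidistributed orbit. On the space of translates of lattices of $\R^d$, $d\geq 3$, they are the translates with no multiplicatively very well approximable multiple. The new ingredient is a bound on the number of very good inhomogeneous approximations, which replaces the linearization technique of unipotent dynamics. For almost every pair of real numbers, we also obtain an asymptotic formula for the number of solutions of the inhomogeneous Littlewood inequality, uniform in both shifts.

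\medskip\noindent\textsc{R\'esum\'e.}
Pour une action diagonalisable de rang sup\'erieur sur un fibr\'e arithm\'etique en tores, nous caract\'erisons les points d'orbite \'equidistribu\'ee dans presque chaque fibre. Nous comptons aussi les solutions du probl\`eme de Cassels, uniform\'ement en les termes inhomog\`enes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}

A \emph{grid} is a translate of a unimodular lattice of $\R^d$. Grids form a torus bundle over the space of lattices, and a measure $\mu$ on the base has a distinguished lift $\lambda$, which is the Haar measure on each fiber. Using asynchronous rotations, Maucourant \cite{Ma} proved for a large class of such bundles and measures that $\lambda$ inherits the ergodicity of $\mu$ under a diagonal element. Thus almost every point of almost every fiber is equidistributed. In inhomogeneous Diophantine approximation, however, the point of the fiber is the shift, and one wants to understand \emph{every} shift.

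For a single diagonal element, the hyperbolicity of the fiber dynamics leaves no hope of a simple answer. For the full diagonal group and $d\geq 3$, two rigidity results are available. Shapira \cite{Sh}, using an idea of Lindenstrauss and Weiss \cite{LW}, showed that for almost every lattice, the product of the coordinates takes a dense set of values on each of its translates. This solved a problem of Cassels. Einsiedler and Lindenstrauss \cite{EL} classified the invariant lifts of the Haar measure. Comparing with Ratner's theory \cite{Ra}, the missing statement is the one describing the distribution of individual orbits.

The difficulty is that the bundle contains closed invariant subsets, made of torsion points of the fibers, near which an orbit may linger. For unipotent flows, polynomial divergence controls this, through the linearization method of Dani and Margulis \cite{DM}. For the diagonal group, the set of times spent near the zero section is a union of simplices, one for each point of the grid whose coordinates have a small product. Large simplices of many different sizes can fill any proportion of the space, while each of them is negligible. We prove that above a typical lattice, no grid produces such a packing.

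\subsection{Resonant grids}

Let $\mathbf{G}_0\subset\SL(d)$ be a connected, $\Q$-almost simple $\Q$-group, acting absolutely irreducibly on $V=\R^d$. We assume that the identity component $G_0$ of $\mathbf{G}_0(\R)$ has no compact factor, and put $\Gamma_0=G_0\cap\SL(d,\Z)$. Then
$$X=G_0/\Gamma_0,\qquad Y=G/\Gamma=(G_0\ltimes\R^d)/(\Gamma_0\ltimes\Z^d)$$
are the space of lattices $g\Z^d$, $g\in G_0$, and the space of their translates. Let $\mu$ and $\lambda$ be their Haar probability measures, and $\pi:Y\to X$ the projection. The grids $y=x+v$ are said to lie \emph{above} the lattice $x$. The \emph{multiples} of $y$ are the grids $qy=x+qv$, where $q\geq 1$ is an integer.

Let $A=\{a_t\}_{t\in\R^r}$ be a connected $\R$-diagonalizable subgroup of $G_0$, of dimension $r\geq 2$. It need not be maximal. We fix a basis of eigenvectors of determinant $\pm1$. In the corresponding coordinates, $(a_tp)_i=e^{\chi_i(t)}p_i$ with $\sum_i\chi_i=0$. Put
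$$\|p\|=\max_i|p_i|,\qquad N(p)=|p_1\cdots p_d|,\qquad |t|=\max_i|\chi_i(t)|.$$
The function $N$ is $A$-invariant. Fix a bounded convex open set $\Omega\subset\R^r$ containing $0$, write $\Omega_T=T\Omega$, and denote Lebesgue measure by $|\cdot|$. A grid $y$ is \emph{equidistributed} if the measures
$$\nu_{y,T}=\frac1{|\Omega_T|}\int_{\Omega_T}\delta_{a_ty}\,dt$$
converge weakly to $\lambda$ as $T\to\infty$. For $p\in V$ and $R\geq1$, consider the convex polyhedron
$$\Delta_R(p)=\{t\in\R^r\,:\,\|a_tp\|\leq R\}.$$

\begin{defi}
A grid $y$ is \emph{resonant} if, for some $q\geq1$ and $R\geq 1$,
$$\limsup_{T\to\infty}\ \sup_{p\in qy}\ \frac{|\Delta_R(p)\cap\Omega_T|}{|\Omega_T|}>0.$$
\end{defi}

In words, a single point of a multiple of $y$ stays bounded for a positive proportion of the time. This is an evident obstruction to equidistribution. Our main result says that it is the only one.

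\begin{thm}\label{main}
For $\mu$-almost every $x\in X$, the following holds.
\begin{enumerate}
\item A grid above $x$ is equidistributed if and only if it is not resonant.
\item For every $F\in C_c(Y)$ and $\epsilon>0$, there is an integer $Q$ such that for every $T\geq Q$ and every grid $y$ above $x$, either
$$|\nu_{y,T}(F)-\lambda(F)|\leq\epsilon,$$
or there are $q\leq Q$ and $p\in qy$ with $|\Delta_Q(p)\cap\Omega_T|\geq|\Omega_T|/Q$.
\end{enumerate}
\end{thm}

The second statement is modelled on the uniform version of Ratner's theorem in \cite{DM}. The proof gives no rate of convergence, because it uses the measure classification of \cite{EL}.

\subsection{Main example, and a related counting result}

Take $G_0=\SL(d,\R)$, $d\geq3$, and let $A$ be the group of all positive diagonal matrices in $G_0$. Resonance is then a classical Diophantine condition. Call a grid \emph{multiplicatively very well approximable} if it contains a point with $N(p)=0$, or if for some $\epsilon>0$ it contains infinitely many points with $N(p)\leq\|p\|^{-\epsilon}$.

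\begin{cor}\label{vwa}
Let $d\geq3$. For almost every unimodular lattice of $\R^d$, a translate of this lattice is equidistributed under the diagonal group if and only if none of its multiples is multiplicatively very well approximable.
\end{cor}

Taking Fourier coefficients along the fibers turns this into a statement on uniform distribution modulo one.

\begin{cor}\label{modone}
Let $d\geq 3$. For almost every $g\in\SL(d,\R)$, the following holds for every $\theta\in\R^d$ such that $g(\Z^d+\theta)$ is not resonant. The numbers $\langle m,\theta\rangle$, where
$$m\in\Z^d,\qquad 1\leq N({}^tg^{-1}m)\leq2,\qquad \|{}^tg^{-1}m\|\leq H,$$
become uniformly distributed modulo $1$ as $H\to\infty$.
\end{cor}

For $d=3$ there are about $(\log H)^2$ such vectors $m$. They form a set as sparse as Furstenberg's semigroup $\{2^i3^j\}$, for which the corresponding problem is tied to the $\times2,\times3$ conjecture.

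We now turn to Cassels' problem. Write $\langle s\rangle$ for the distance from $s\in\R$ to $\Z$. Shapira \cite{Sh} proved that almost every $(\alpha_1,\alpha_2)$ satisfies
$$\liminf_{|n|\to\infty}|n|\,\langle n\alpha_1-\gamma_1\rangle\langle n\alpha_2-\gamma_2\rangle=0\quad\text{for all }\gamma_1,\gamma_2\in\R.$$
Gorodnik and Vishe \cite{GV} gained a power of a five times iterated logarithm, and Kim \cite{Ki} computed the dimension of the exceptional set. See \cite{AGVY} for a $p$-adic version, and \cite{HSSZ} for results which are uniform in one of the two shifts. These works produce solutions. We count them.

\begin{thm}\label{count}
Let $k\geq2$. For almost every $\alpha\in\R^k$ and every $\epsilon>0$,
$$\#\Big\{1\leq n\leq H\,:\,n\prod_{i=1}^k\langle n\alpha_i-\gamma_i\rangle<\epsilon\Big\}=\Big(\frac{2^k\epsilon}{k!}+o(1)\Big)(\log H)^k$$
as $H\to\infty$, uniformly in $\gamma\in\R^k$.
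\end{thm}

For $\gamma=0$, such formulas go back to Wang and Yu \cite{WY}. Here the shift may depend on $\alpha$ and on $H$ in an arbitrary way. Resonant shifts need not be excluded, since all the invariant lifts give the same mean value to the counting function.

\subsection{Plan of the paper}

In Section \ref{lifts}, we list the invariant lifts of $\mu$, following \cite{EL}.

Section \ref{small} contains the main new estimate (Theorem \ref{few}): above a typical lattice, a grid has only $O(K\log K)$ points with $\|p\|\leq H$ and $N(p)\leq H^{-1/K}$. Disjointness of the associated simplices would only give $O(K^{d-1})$.

In Section \ref{proofmain}, we deduce that only finitely many polyhedra matter near the zero section, and we prove Theorem \ref{main} and its corollaries.

In Section \ref{counting}, which does not depend on Sections \ref{small} and \ref{proofmain}, we prove Theorem \ref{count}.

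\section{The space $\mathcal{M}_\mu$}\label{lifts}

As in \cite{Ma}, let $\mathcal{M}_\mu$ be the set of probability measures on $Y$ which project to $\mu$.

\subsection{Invariant lifts}

For $v\in\Q^d$, the orbit $G_0(\Z^d+v)$ is a finite cover of $X$. Let $\lambda_v$ be its $G_0$-invariant probability measure, and $\lambda_{v,w}$ the image of $\lambda_v$ under $y\mapsto y+w$. Let $V^0\subset V$ be the space of $A$-fixed vectors. Since some $\chi_i$ is nonzero, $N$ vanishes on $V^0$.

We use the following case of \cite[Theorem 1.6]{EL}. It applies because $\mathbf{G}_0\ltimes V$ is perfect, $G$ is generated by unipotent elements, and $r\geq2$.

\medskip\noindent
\emph{A measure of $\mathcal{M}_\mu$ which is invariant and ergodic under $\{a_t\}_{t\in\Z^r}$ is the homogeneous measure on an orbit $gL\Gamma$, where $g\in G$ and $L$ has finite index in the real points of a $\Q$-subgroup $\mathbf{L}$ of $\mathbf{G}_0\ltimes V$.}

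\begin{lem}\label{classif}
Every $A$-invariant $\nu\in\mathcal{M}_\mu$ is an average of $\lambda$ and of measures $\lambda_{v,w}$ with $v\in\Q^d$ and $w\in V^0$.
\end{lem}

\begin{proof}
By Moore's theorem, $\mu$ is ergodic under $\{a_t\}_{t\in\Z^r}$. So the ergodic components of $\nu$ under this group belong to $\mathcal{M}_\mu$, and we may consider one of them. The group $\mathbf{L}$ projects onto $\mathbf{G}_0$, hence $\mathbf{L}\cap V$ is a $\mathbf{G}_0$-invariant subspace. If it is $V$, the measure is $\lambda$.

Otherwise $\mathbf{L}$ is a Levi subgroup defined over $\Q$, so it is the stabilizer of a rational point for the affine action on $V$. The measure is then some $\lambda_{v,w}$ with $v\in\Q^d$, $w\in V$. For $t\in\Z^r$ we have $\lambda_{v,w}=\lambda_{v,a_tw}$. If $qv\in\Z^d$, comparing supports shows that $q(a_tw-w)$ lies in every lattice of $X$. As $G_0$ is connected, this vector is $G_0$-fixed, so it is zero. Hence $w\in V^0$.
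\end{proof}

\subsection{Limits of averages}\label{limits}

Suppose that the averages of $\delta_{a_tx}$ over the dilates of some convex body converge to $\mu$. Take any grids $y_n$ above $x$, and average $\delta_{a_ty_n}$ over dilates of ratio $T_n\to\infty$. Since $\pi$ is proper, these averages form a tight sequence. Its limit points lie in $\mathcal{M}_\mu$, and they are $A$-invariant by the F\o lner property. Lemma \ref{classif} therefore describes them.

\section{On the number of points with small product in a grid}\label{small}

The group $A$ plays no role in this section, except through the choice of coordinates.

\begin{thm}\label{few}
There are a constant $C=C(d)$ and a measurable function $H_0$ on $X$, finite almost everywhere, with the following property. If $H\geq H_0(x)$ and $2\leq K\leq(\log H)^{1/6}$, then every grid $y$ above $x$ satisfies
$$\#\{p\in y\,:\,\|p\|\leq H,\ N(p)\leq H^{-1/K}\}\leq CK\log K.$$
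\end{thm}

The idea is to treat $n$ points of the grid as one vector of $V^n$. Modulo the diagonal, the unknown shift disappears and this is a short lattice vector. We show that short vectors are confined to a rational subspace. This step combines quantitative non-divergence with a Harder--Narasimhan filtration, as in the work of Breuillard and de Saxc\'e \cite{BdS}; the use of such filtrations in the subspace theorem goes back to \cite{FW}. Here the subspace turns out to be $G_0$-invariant, so it expresses affine relations between the $n$ points. A combinatorial argument shows that no such system of relations exists when $n$ is large.

\subsection{Two classical estimates}

The first one is the Remez inequality of \cite{BG}. If $P$ is a real polynomial of degree at most $\ell$, $B\subset\R^D$ is a convex body and $\omega\subset B$ has positive measure, then
\begin{equation}\label{remez}
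\sup_B|P|\leq\Big(\frac{4D|B|}{|\omega|}\Big)^{\ell}\sup_\omega|P|.
\end{equation}
Consequently $|P|<\epsilon\sup_B|P|$ on a proportion at most $4D\epsilon^{1/\ell}$ of $B$. Integrating this bound gives, for $P\neq0$,
\begin{equation}\label{mahler}
\sup_B\log|P|\leq\frac1{|B|}\int_B\log|P|+4D\ell.
\end{equation}

The second one is the theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM}, in the following form.

\begin{lem}\label{km}
Let $B\subset\R^D$ be a ball and $\varphi:\R^D\to\mathbf{GL}(k,\R)$ a polynomial map of degree at most $\ell$. Assume that for every nonzero primitive subgroup $\Lambda\subset\Z^k$, the covolume of $\varphi(u)\Lambda$ is at least $1$ for some $u\in B$. Then the set of $u\in B$ for which $\varphi(u)\Z^k$ has a nonzero vector of length $<\epsilon$ has measure at most $C_0^k\,\epsilon^{1/(k\ell)}|B|$, where $C_0\geq1$ depends only on $D$.
\end{lem}

Indeed, by \eqref{remez} the coordinates of $\varphi(u)$ acting on an exterior power are $(4D,1/(k\ell))$-good in the sense of \cite{KM}. That paper uses supremum norms, so one applies its theorem to $\sqrt k\,\varphi$, with $\rho=1/k$.

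\subsection{Reduction step}

Since $G_0$ has no compact factor, its Lie algebra has a basis $\xi_1,\dots,\xi_D$ of nilpotent matrices. The map
$$\psi(u)=\exp(u_1\xi_1)\cdots\exp(u_D\xi_D)$$
is polynomial, say of degree $\ell$. It is a diffeomorphism from a small closed ball $B$ centered at $0$ onto a neighborhood of the identity. Fix $g_0\in G_0$ and put $g(u)=g_0\psi(u)$.

An \emph{$(n,K)$-array} is a $d\times n$ integer matrix $b=(b_{ij})$ with
$$|b_{ij}|\leq K,\qquad \sum_{i=1}^d b_{ij}=0\quad\text{for every }j.$$
A lattice \emph{realizes $b$ at scale $M$} if one of its translates contains $n$ distinct points $p^1,\dots,p^n$ such that
\begin{equation}\label{realize}
|p^j_i|\leq e^{-M(b_{ij}+1)}\quad\text{for all }i,j.
\end{equation}

\begin{prop}\label{array}
There are constants $C_1$, depending only on $d$, and $C_2$, depending on $G_0$ and on the chart $g:B\to G_0$, with the following property. Let $K\geq2$, $n>C_1K\log K$ and $M\geq C_2n^2$. For every $(n,K)$-array $b$,
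$$\big|\{u\in B\,:\,g(u)\Z^d\text{ realizes $b$ at scale }M\}\big|\leq C_2^n\,e^{-M/(C_2n)}.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{few}, assuming Proposition \ref{array}]
Put $n(K)=\lfloor C_1K\log K\rfloor+1$. Let $M$ and $K$ be integers with $2\leq K\leq M^{1/4}$. Then $n(K)=O(M^{1/4}\log M)$, and there are at most $(2K+1)^{dn(K)}$ arrays of size $(n(K),K)$. For large $M$, the set of $u$ for which one of them is realized at scale $M$ has therefore measure at most $e^{-\sqrt M}$. This is summable over $K$ and $M$, and countably many charts cover $G_0$. By the Borel--Cantelli lemma, for almost every $x$ there is an integer $m(x)$ such that $x$ realizes no $(n(K),K)$-array at scale $M$, whenever $M\geq m(x)$ and $2\leq K\leq M^{1/4}$. The least such $m(x)$ is measurable, because realizing an array is a $\sigma$-compact condition.

Now let $H,K$ be as in the theorem, with $H$ large in terms of $m(x)$. Put
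$$M=\Big\lfloor\frac{\log H}{2dK}\Big\rfloor,\qquad K'=\lceil 5d^2K\rceil.$$
Then $M\geq(\log H)^{5/6}/(4d)$, so $M\geq m(x)$ and $K'\leq M^{1/4}$. If $\|p\|\leq H$ and $N(p)\leq H^{-1/K}$, the numbers $s_i=-M^{-1}\log|p_i|$ belong to $[-4dK,+\infty]$ and their sum is at least $2d$. Hence the numbers $\lfloor s_i\rfloor-1$ are at least $-4dK-2$ and have a nonnegative sum. Decrease them to integers $b_i\geq-4dK-2$ with sum zero. Then $|b_i|\leq K'$ and $|p_i|\leq e^{-M(b_i+1)}$. A grid above $x$ thus contains fewer than $n(K')$ such points.
\end{proof}

The rest of the section proves Proposition \ref{array}. We fix $b$ and $M\geq C_2n^2$, where $C_2$ is large.

\subsection{An invariant exceptional subspace}

For $1\leq i\leq d$, give $\R^n$ the Euclidean norm defined by $\|\zeta\|_i^2=\sum_je^{2Mb_{ij}}\zeta_j^2$. Give $V^n=V\otimes\R^n$ the orthogonal sum of these norms:
$$\|(p^1,\dots,p^n)\|_b^2=\sum_{i,j}e^{2Mb_{ij}}|p_i^j|^2.$$
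The group $G_0$ acts diagonally on $V^n$. Let $\one=(1,\dots,1)\in\R^n$, and let $\mathcal{W}$ be the set of rational subspaces of $V^n$ containing the diagonal $V\otimes\one$. For $W\in\mathcal{W}$, let $c_W(g)$ be the covolume of $g(W\cap(\Z^d)^n)$ in $gW$, and put
$$h(W)=\frac1{|B|}\int_B\log c_W(g(u))\,du.$$
Only finitely many $W$ have $h(W)$ below a given bound. The usual inequality for covolumes \cite[Lemma 5.6]{EMM} gives
\begin{equation}\label{submod}
h(W+W')+h(W\cap W')\leq h(W)+h(W').
\end{equation}

Suppose that $W=V\otimes E$, where $E\subset\R^n$ is rational and contains $\one$. Then $G_0$ preserves $W$ and acts on it with determinant one. So for every $g\in G_0$,
\begin{equation}\label{product}
c_W(g)=\prod_{i=1}^d\cov_i(E),
\end{equation}
where $\cov_i(E)$ is the covolume of $E\cap\Z^n$ for the norm $\|\cdot\|_i$.

By the Borel density theorem and Burnside's theorem, some finite set $\mathcal{F}\subset\Gamma_0$ spans the algebra of rational $d\times d$ matrices. Any $\mathcal{F}$-invariant $W\in\mathcal{W}$ is therefore of the form $V\otimes E$.

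\begin{lem}\label{almostinv}
There is $C_3$, independent of $b$, $n$ and $M$, such that $h(\gamma W)\leq h(W)+C_3n$ for all $W\in\mathcal{W}$ and $\gamma\in\mathcal{F}$.
\end{lem}

\begin{proof}
The function $c_W^2$ is a polynomial of degree at most $2dn$ in the entries of $g$, and $c_{\gamma W}(g)=c_W(g\gamma)$. As $G_0$ is connected, the compact set $g(B)\mathcal{F}$ is contained in $g_0\psi(B)^l$ for some $l$. The polynomial map
$$(u^1,\dots,u^l)\in B^l\mapsto g_0\psi(u^1)\cdots\psi(u^l)$$
sends a fixed neighborhood of $0$ into $g(B)$. By \eqref{remez}, and then \eqref{mahler},
$$h(\gamma W)\leq\sup_{g(B)\mathcal{F}}\log c_W\leq\sup_{g(B)}\log c_W+O(n)\leq h(W)+O(n).\qedhere$$
\end{proof}

\begin{lem}\label{subspace}
There are $\kappa\in[M/4,M/2]$ and a subspace $W_0=V\otimes E$ which minimizes $\phi(W)=h(W)+\kappa\dim W$ over $\mathcal{W}$.
\end{lem}

\begin{proof}
As a function of $\kappa$, the minimum of $\phi$ is the lower envelope of at most $dn$ affine functions, one for each dimension. So a single subspace $W_0$ is a minimizer throughout some subinterval of $[M/4,M/2]$ of length $2\tau=M/(4dn)$. Let $\kappa$ be the midpoint. Using minimality at the two endpoints, we get $\phi(W)\geq\phi(W_0)+\tau$ whenever $\dim W\neq\dim W_0$.

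Suppose that $\gamma W_0\neq W_0$ for some $\gamma\in\mathcal{F}$. By \eqref{submod} and Lemma \ref{almostinv},
$$2\phi(W_0)+2\tau\leq\phi(W_0+\gamma W_0)+\phi(W_0\cap\gamma W_0)\leq2\phi(W_0)+C_3n.$$
This is impossible when $C_2>4dC_3$. Hence $W_0$ is $\mathcal{F}$-invariant.
\end{proof}

Denote by $f_1,\dots,f_n$ the restrictions to $E$ of the coordinate forms of $\R^n$.

\begin{lem}\label{dichotomy}
If two of the forms $f_j$ coincide, the conclusion of Proposition \ref{array} holds.
\end{lem}

\begin{proof}
Assume $f_1=f_2$. Then $k=dn-\dim W_0$ is positive. Identify the image of $(\Z^d)^n$ in $V^n/W_0$ with $\Z^k$, and identify $V^n/W_0$, with its quotient norm, isometrically with $\R^k$. The map $e^\kappa g(u)$ induces a polynomial map $\varphi(u)\in\mathbf{GL}(k,\R)$ of degree at most $\ell$. Primitive subgroups of $\Z^k$ correspond to rational subspaces $W\supset W_0$. The covolume of the image of such a subgroup under $\varphi(u)$ is
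$$e^{\kappa(\dim W-\dim W_0)}\,c_W(g(u))/c_{W_0}(g(u)).$$
Its logarithm has mean $\phi(W)-\phi(W_0)\geq0$ on $B$. So Lemma \ref{km} applies.

Suppose that the distinct points $p^j=g(u)(z^j+v)$, with $z^j\in\Z^d$, satisfy \eqref{realize}. Since $z^1\neq z^2$, the vector $z=(z^1,\dots,z^n)$ is not in $W_0$. On the other hand $g(u)z$ is congruent to $(p^1,\dots,p^n)$ modulo $W_0$. It gives a nonzero vector of $\varphi(u)\Z^k$ of length at most
$$e^{\kappa}\sqrt{dn}\,e^{-M}<e^{-M/4}.$$
The set of such $u$ has measure at most $C_0^{dn}e^{-M/(4d\ell n)}|B|$.
\end{proof}

\subsection{An inequality for subsets}

From now on we assume that the forms $f_j$ are distinct, and we aim at $n\leq C_1K\log K$. Since they all take the value $1$ at $\one$, no two of them are proportional.

For a nonempty $S\subset\{1,\dots,n\}$, let $\rk S$ be the rank of $(f_j)_{j\in S}$. Thus $\rk S\geq2$ as soon as $\#S\geq2$. A \emph{basis} of $S$ is a maximal subset $I\subset S$ indexing independent forms. Put
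$$b_i(I)=\sum_{j\in I}b_{ij},\qquad m(S)=\sum_{i=1}^d\max_{j\in S}b_{ij}.$$

\begin{lem}\label{star}
For every nonempty $S$ and all bases $I_1,\dots,I_d$ of $S$,
\begin{equation}\label{key}
\sum_{i=1}^db_i(I_i)\leq m(S)-\frac{\rk S-1}{4}.
\end{equation}
\end{lem}

\begin{proof}
Both sides vanish if $\#S=1$, so assume $\rk S\geq2$. Let $E'\subset E$ be the subspace of vectors which are constant on $S$. It contains $\one$ and has codimension $\rk S-1$ in $E$. The inequality $\phi(V\otimes E)\leq\phi(V\otimes E')$ and \eqref{product} give
$$\sum_i\log\frac{\cov_i(E)}{\cov_i(E')}\leq-\kappa d\,(\rk S-1).$$
The ratio on the left is the covolume of the quotient lattice in $E/E'$. Let $E_S\subset\R^S$ be the image of $E$ under restriction of coordinates. Restriction induces an isomorphism $E/E'\to E_S/\R\one_S$, which does not increase $\|\cdot\|_i$ and maps integer points to integer points. Therefore
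$$\frac{\cov_i(E)}{\cov_i(E')}\geq\frac{\cov_i(E_S)}{\|\one_S\|_i}.$$
By the Cauchy--Binet formula, $\cov_i(E_S)^2=\sum_I\delta_I^2e^{2Mb_i(I)}$. Here $I$ runs over the bases of $S$, and the $\delta_I$ are the corresponding minors of a $\Z$-basis of $E_S\cap\Z^S$. They are nonzero integers, so $\cov_i(E_S)\geq e^{Mb_i(I_i)}$. Also $\|\one_S\|_i\leq\sqrt n\,\exp(M\max_{j\in S}b_{ij})$. Altogether,
$$M\Big(\sum_ib_i(I_i)-m(S)\Big)\leq-\kappa d\,(\rk S-1)+\frac d2\log n.$$
Since $\kappa\geq M/4\geq\log n$ and $d\geq2$, the right-hand side is at most $-M(\rk S-1)/4$.
\end{proof}

Recall that $\sum_ib_i(I)=0$ for every $I$. Taking all the $I_i$ equal in \eqref{key}, we get
\begin{equation}\label{rankbound}
\rk S\leq4m(S)+1\leq4dK+1.
\end{equation}
In particular the integer $m(S)$ is at least $1$ when $\#S\geq2$. It remains to bound the number of forms in terms of their rank.

\begin{lem}\label{lowrank}
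There is a nondecreasing function $\sigma$, depending only on $d$, such that $\#S\leq\sigma(\rk S)$ for every $S$.
\end{lem}

\begin{proof}
Put $\sigma(1)=1$, and let $S$ have rank $s\geq2$. Choose a maximal subset $S'\subset S$ among those which have at least $s$ elements, and in which any $s$ elements form a basis. For each $i$, let $j_i\in S'$ maximize $b_{ij}$ over $S'$.

If $\#S'\geq s-1+d$, there is a set $J\subset S'$ of $s-1$ elements containing no $j_i$. The bases $I_i=J\cup\{j_i\}$ of $S'$ satisfy $\sum_ib_i(I_i)=m(S')$, contradicting \eqref{key}. So $\#S'\leq s+d-2$. By maximality, each form $f_j$, $j\in S$, lies in the span of $s-1$ forms indexed by $S'$. We may thus take $\sigma(s)=\binom{s+d-2}{s-1}\sigma(s-1)$.
\end{proof}

Define the widths
$$w_i(S)=\max_{j\in S}b_{ij}-\min_{j\in S}b_{ij},\qquad w(S)=\sum_iw_i(S).$$
Subtracting any column of $b$ indexed by $S$ shows that $m(S)\leq w(S)$. Also $w(S)\leq 2dK$.

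\begin{lem}\label{cut}
Every $S$ with $\#S\geq2$ has a partition into nonempty sets $S^+,S^-$ such that
$$\rk S^++\rk S^-\leq\rk S+3d,\qquad w(S^\pm)\leq\Big(1-\frac1{3d}\Big)w(S).$$
\end{lem}

\begin{proof}
Choose $i$ with $w_i(S)\geq w(S)/d>0$. For $s\in\R$, put
$$S_s^+=\{j\in S:b_{ij}>s\},\qquad S_s^-=\{j\in S:b_{ij}\leq s\}.$$
Build a basis $I^+$ of $S$ greedily, examining the indices in decreasing order of $b_{ij}$. Build $I^-$ in the same way in increasing order. Then $\#(I^\pm\cap S_s^\pm)=\rk S_s^\pm$ for every $s$, the empty set having rank zero. Hence
\begin{align*}
b_i(I^+)-b_i(I^-)&=\int_\R\big(\#(I^+\cap S^+_s)-\#(I^-\cap S^+_s)\big)\,ds\\
&=\int_\R\big(\rk S_s^++\rk S_s^--\rk S\big)\,ds.
\end{align*}
Apply \eqref{key} with $I_i=I^+$ and all the other bases equal to $I^-$. It shows that this integral is at most $m(S)\leq d\,w_i(S)$. The integrand is nonnegative, so it is at most $3d$ for some $s$ in the middle third of the interval $[\min_Sb_{ij},\max_Sb_{ij}]$. For this $s$, both sets $S_s^\pm$ are nonempty and $w_i(S_s^\pm)\leq\frac23w_i(S)$.
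\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{array}}

Start from $\{1,\dots,n\}$, and use Lemma \ref{cut} repeatedly to split every set of rank greater than $3d$. A set which is split has $w(S)\geq m(S)\geq 1$. So the process stops after $O(\log K)$ generations.

Put $e(S)=\max(\rk S-3d,0)$. At each splitting,
$$e(S^+)+e(S^-)\leq e(S).$$
This follows from Lemma \ref{cut} if both terms on the left are positive, and from $\rk S^\pm\leq\rk S$ otherwise. The sets which are split have $e(S)\geq1$. By \eqref{rankbound}, each generation contains at most $4dK+1$ of them.

The final partition has therefore $O(K\log K)$ pieces. By Lemma \ref{lowrank}, each piece has at most $\sigma(3d)$ elements. This gives $n\leq C_1K\log K$, with $C_1$ depending only on $d$. For larger $n$, two of the forms $f_j$ must coincide, and Lemma \ref{dichotomy} applies. \qed

\section{Proof of Theorem \ref{main}}\label{proofmain}

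After rescaling $\Omega$, we may assume that $|t|\leq1$ on $\Omega$. Put $X_m=\{x\in X:H_0(x)\leq e^m\}$, so that $\mu(X_m)\to1$. We fix a lattice $x$ with $H_0(x)<\infty$, at which the averages over $\Omega_T$ of all functions of $C_c(X)$, and of the indicator functions of the sets $X_m$, converge to their integrals. By the pointwise ergodic theorem for $\R^r$-actions, almost every $x$ has these properties.

If $t\in\Delta_R(p)$, each coordinate of $a_tp$ has modulus between $N(p)R^{1-d}$ and $R$. It follows that
\begin{equation}\label{diam}
\operatorname{diam}\Delta_R(p)\leq d\log R-\log N(p).
\end{equation}

\subsection{Non-concentration near the zero section}

\begin{prop}\label{linearization}
For every $R\geq1$ and $\eta>0$, there are $M_0$, $J$ and $T_0$ such that for every $T\geq T_0$ and every grid $y$ above $x$, the set
$$\Omega_T\cap\bigcup\big\{\Delta_R(p)\,:\,p\in y,\ N(p)\leq e^{-M_0}\big\}$$
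is covered by at most $J$ of these polyhedra, together with a set of measure at most $\eta|\Omega_T|$.
\end{prop}

\begin{proof}
Let $\epsilon\in(0,1)$ be small. Let $M_0\geq\max(64,d\log R)$ be a power of $2$, so large that $\mu(X_{M_0})>1-\eta/2$. For large $T$, the times $t\in\Omega_T$ with $a_tx\notin X_{M_0}$ have measure at most $\eta|\Omega_T|/2$. We discard them.

Let $M$ be a power of $2$ with $M_0\leq M\leq\epsilon T$. Let $P_M$ be the set of $p\in y$ with $e^{-2M}<N(p)\leq e^{-M}$. Let $Z_M$ be the set of remaining times which belong to $\Delta_R(p)$ for some $p\in P_M$. By \eqref{diam}, each of these polyhedra has diameter at most $3M$. Put
$$K=\min\big(M^{1/6}/2,\ T/M\big)\geq1,\qquad H=e^{2KM}.$$

Take $t\in Z_M$. If $p\in P_M$ and $\Delta_R(p)$ meets the ball of center $t$ and radius $KM$, then
$$\|a_tp\|\leq Re^{KM}\leq H,\qquad N(a_tp)\leq H^{-1/(2K)}.$$
We have $H\geq e^{M_0}\geq H_0(a_tx)$ and $2\leq2K\leq(\log H)^{1/6}$. By Theorem \ref{few} applied to the grid $a_ty$, there are $O(K\log2K)$ such points $p$. So the part of $Z_M$ lying in this ball has measure $O(M^rK\log2K)$.

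Since $KM\leq T$, the set $Z_M$ is covered by $O((T/KM)^r)$ such balls, centered on a maximal $KM$-separated subset. As $r\geq2$, we get
$$\frac{|Z_M|}{|\Omega_T|}=O\Big(\frac{\log2K}{K^{r-1}}\Big)=O(K^{-1/2})=O\big(M^{-1/12}+(M/T)^{1/2}\big).$$
The implied constants depend only on $d$, $A$ and $\Omega$. The sum over $M$ is $O(M_0^{-1/12}+\epsilon^{1/2})$, which is less than $\eta/2$ for suitable $M_0$ and $\epsilon$.

The points not yet considered satisfy $N(p)\leq e^{-\epsilon T}$. If $\Delta_R(p)$ meets $\Omega_T$, they also satisfy $\|p\|\leq Re^T\leq e^{2T}$. For large $T$, Theorem \ref{few} with $H=e^{2T}$ and $K=2/\epsilon$ bounds their number by a constant $J$.
\end{proof}

\subsection{Proof of (2)}

Suppose that (2) fails for some $F$ and $\epsilon$. For each $n$ there are then $T_n\geq n$ and a grid $y_n$ above $x$ such that $\nu_n=\nu_{y_n,T_n}$ satisfies $|\nu_n(F)-\lambda(F)|>\epsilon$, and
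\begin{equation}\label{nobig}
|\Delta_n(p)\cap\Omega_{T_n}|<|\Omega_{T_n}|/n\quad\text{for all }q\leq n,\ p\in qy_n.
\end{equation}
By \S\ref{limits}, we may assume that $\nu_n$ converges to an $A$-invariant $\nu\in\mathcal{M}_\mu$. It is different from $\lambda$. By Lemma \ref{classif}, there are $q$, $R$ and $\eta>0$ such that
$$\nu\big(\{y\,:\,qy\text{ contains some }p\in V^0\text{ with }\|p\|<R\}\big)>\eta.$$

Take $M_0$ and $J$ from Proposition \ref{linearization}, and consider the open set
$$U=\{y\,:\,qy\text{ contains some }p\text{ with }\|p\|<R,\ N(p)<e^{-M_0}\}.$$
Since $N$ vanishes on $V^0$, we have $\nu(U)>\eta$. But $qy_n$ is a grid above $x$, so Proposition \ref{linearization} and \eqref{nobig} give $\nu_n(U)\leq\eta+J/n$ for large $n$. As $U$ is open, $\nu(U)\leq\eta$. This is a contradiction.

\subsection{Proof of (1)}

If $y$ is not resonant, the second alternative of (2) fails for all large $T$. Hence $y$ is equidistributed.

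Conversely, suppose that $T_n\to\infty$, $p^n\in qy$ and $|\Delta_R(p^n)\cap\Omega_{T_n}|\geq\delta|\Omega_{T_n}|$ with $\delta>0$. Choose $i$ with $\chi_i\neq0$, and $\epsilon>0$. The times $t$ such that $\epsilon<|(a_tp^n)_i|\leq R$ lie in a slab of bounded width, which occupies a vanishing proportion of $\Omega_{T_n}$. So $\liminf\nu_{y,T_n}(Y_\epsilon)\geq\delta$, where $Y_\epsilon$ is the closed set of grids $y'$ such that $qy'$ meets the box $\{\|p\|\leq R,\ |p_i|\leq\epsilon\}$. Multiplication by $q$ preserves $\lambda$, so $\lambda(Y_\epsilon)$ is at most the volume $2\epsilon(2R)^{d-1}$ of this box. For small $\epsilon$ this is less than $\delta$, and $y$ is not equidistributed. \qed

\subsection{Proof of the corollaries}

Here $A$ is the full diagonal group, $r=d-1$, and we write $t_i=\chi_i(t)$.

\begin{proof}[Proof of Corollary \ref{vwa}]
Suppose that $y$ is resonant, and take $q$, $R$, $T_n$, $p^n$ as above. By \eqref{diam}, $N(p^n)\leq e^{-cT_n}$ for some $c>0$ and all large $n$, while $\|p^n\|\leq Re^{T_n}$. Either some $N(p^n)$ is zero, or there are infinitely many distinct $p^n$. In both cases $qy$ is multiplicatively very well approximable.

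Conversely, suppose first that $p\in qy$ has $p_l=0$. For $R\geq\|p\|$, the polyhedron $\Delta_R(p)$ contains the cone $\{t_i\leq0\text{ for }i\neq l\}$. This cone has nonempty interior, so $y$ is resonant. Suppose next that $\|p\|\geq1$ and $N(p)=e^{-M}\leq\|p\|^{-\epsilon}$. Then $\Delta_1(p)$ is a simplex of volume proportional to $M^{d-1}$. On it,
$$t_i\leq-\log|p_i|\leq M+(d-1)\log\|p\|\leq(1+d/\epsilon)M.$$
So it lies in $\Omega_T$ for some $T$ proportional to $M$. If $qy$ has infinitely many such points, $M$ is unbounded and $y$ is resonant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{modone}]
Take $\Omega=\{t_i<1\text{ for all }i\}$, with the measure $dt_1\cdots dt_{d-1}$. Let $f$ be the indicator function of
$$\{w\in\R^d\,:\,1\leq N(w)\leq2,\ 1\leq|w_i|\leq e\text{ for }i<d\}.$$
Denote by $x^*$ the dual lattice, and for $l\in\Z$ put
$$F_l(x+v)=\sum_{w\in x^*}f(w)e^{2i\pi l\langle w,v\rangle}.$$
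By Siegel's formula, $F_l$ is continuous $\lambda$-almost everywhere, and $F_0$ is an integrable function on $X$ with positive integral. Moreover $|F_l|\leq F_0$, and $\lambda(F_l)=0$ for $l\neq0$. For almost every $x=g\Z^d$, the ergodic theorem holds for all the truncations $F_0\one_{F_0>L}$, $L\in\mathbf{N}$. Hence $\nu_{y,T}(F_l)\to\lambda(F_l)$ whenever $y=g(\Z^d+\theta)$ is not resonant. Now
$$\int_{\Omega_T}F_l(a_ty)\,dt=\sum_{m\in\Z^d}e^{2i\pi l\langle m,\theta\rangle}\int_{\Omega_T}f(a_{-t}\,{}^tg^{-1}m)\,dt.$$
For $w={}^tg^{-1}m$, the last integral lies in $[0,1]$ and vanishes unless $1\leq N(w)\leq2$. In that case it equals $1$ if $\|w\|\leq e^{T-c}$ and $0$ if $\|w\|\geq e^{T+c}$, for a constant $c$. The case $l=0$ shows that the number of vectors in the corollary is asymptotic to a positive multiple of $(\log H)^{d-1}$. The intermediate range is therefore negligible, and Weyl's criterion concludes.
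\end{proof}

\section{Counting in Cassels' problem}\label{counting}

We prove Theorem \ref{count}. Let $d=k+1$ and $G_0=\SL(d,\R)$. For $t\in\R^k$, write $s=t_1+\dots+t_k$ and $a_t=\operatorname{diag}(e^{t_1},\dots,e^{t_k},e^{-s})$. Put
$$\Sigma_T=\{t\,:\,t_i\geq0,\ s\leq T\},\qquad x_\alpha=\{(n\alpha-m,n)\,:\,m\in\Z^k,\ n\in\Z\}.$$
Thus $|\Sigma_T|=T^k/k!$. Let $\mu_T$ be the average of $\delta_{a_tx_\alpha}$ over $\Sigma_T$.

Fix a positive, even Schwartz function $\phi$ on $\R$ whose Fourier transform is supported in $[-1,1]$. Put $\Phi(p)=\prod_{i\leq d}\phi(p_i)$ and $\Theta(x)=\sum_{p\in x}\Phi(p)$. The function $\Theta$ is continuous, and Siegel's formula gives $\mu(\Theta)=\Phi(0)+\int\Phi$.

\subsection{Equidistribution in the base}

\begin{lem}\label{base}
For almost every $\alpha$, we have $\mu_T\to\mu$ and $\mu_T(\Theta)\to\mu(\Theta)$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{KSW}, for each vector $\tau$ with positive coordinates, the ray $\{a_{u\tau}x_\alpha\}_{u\geq0}$ is equidistributed in $X$ for almost every $\alpha$. By Fubini's theorem, for almost every $\alpha$ this holds in almost every direction $\tau$. Integration in polar coordinates gives the first claim.

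For the second one, Poisson summation gives
$$\Theta(a_tx_\alpha)=\sum_{n\in\Z}\sum_{h\in\Z^k}e^{-s}\phi(e^{-s}n)\prod_{i=1}^k\hat\phi(e^{-t_i}h_i)\;e^{2i\pi n\langle h,\alpha\rangle}.$$
Consider the sum of the terms with $n=0$, and the sum of those with $n\neq0$, $h=0$. Both are bounded for $t_i\geq0$. As $\min t_i\to\infty$, they tend to $\Phi(0)$ and $\int\Phi$ respectively. Let
$$R_T(\alpha)=\sum_{n\neq0,\,h\neq0}c(n,h)e^{2i\pi n\langle h,\alpha\rangle}$$
be the integral of the other terms over $\Sigma_T$. Put $\Pi(h)=\prod_i\max(1,|h_i|)$. Only times with $e^{t_i}\geq\max(1,|h_i|)$ contribute to $c(n,h)$. So $c(n,h)=0$ unless $\|h\|\leq e^T$. Since $\phi(v)=O(\min(1,|v|^{-3/4}))$, we also have
$$c(n,h)=O\big(\Pi(h)^{-1}\min(1,(\Pi(h)/|n|)^{3/4})\big).$$
Hence $\sum_{m\geq1}|c(ma,h)|^2=O(1/(a\Pi(h)))$ for every integer $a\geq1$.

Up to signs, the solutions of $nh=n'h'$ are $(n,h,n',h')=(ma,bu,mb,au)$, with $m\geq1$, coprime $a,b\geq1$, and $u\in\Z^k\setminus\{0\}$. Suppose that $u$ has $j$ nonzero coordinates. The Cauchy--Schwarz inequality gives
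$$\sum_{m\geq1}|c(ma,bu)\,c(mb,au)|=O\big((ab)^{-(1+j)/2}\,\Pi(u)^{-1}\big).$$
Summing over $a,b,\|u\|\leq e^T$ gives $O(T^3)$ for $j=1$, and $O(T^j)$ for $j\geq2$. Thus
$$\int_{[0,1]^k}|R_T|^2\,d\alpha=O(T^3+T^k)=O(T^{2k-1}).$$
By the Borel--Cantelli lemma, $R_T=o(T^k)$ almost surely as $T$ runs over the squares. The integral of $\Theta(a_tx_\alpha)$ over $\Sigma_T$ increases with $T$, so the convergence $\mu_T(\Theta)\to\mu(\Theta)$ extends from the squares to all $T$.
\end{proof}

\subsection{Mean values on the fibers}

Fix $\alpha$ as in Lemma \ref{base}. For a function $f$ on $\R^d$, put $f^\sharp(y)=\sum_{p\in y}f(p)$.

\begin{lem}\label{mean}
If $f$ is Riemann integrable, with compact support in $\R^d\setminus\{0\}$, then
$$\lim_{T\to\infty}\frac1{|\Sigma_T|}\int_{\Sigma_T}f^\sharp(a_ty)\,dt=\int_{\R^d}f,$$
uniformly in the grids $y$ above $x_\alpha$.
\end{lem}

\begin{proof}
By approximation from above and below, we may assume that $f$ is continuous. Differences of points of a grid belong to its lattice, so $f^\sharp=O(\Theta\circ\pi)$. Take any grids $y_n$ above $x_\alpha$, and $T_n\to\infty$. By \S\ref{limits}, we may assume that the corresponding averages $\nu_n$ converge to an $A$-invariant $\nu\in\mathcal{M}_\mu$. The two limits in Lemma \ref{base} make $\Theta\circ\pi$ uniformly integrable along this sequence. Hence $\nu_n(f^\sharp)\to\nu(f^\sharp)$.

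Here $V^0=\{0\}$, so $\nu$ is $\SL(d,\R)$-invariant by Lemma \ref{classif}. The same is true of the Radon measure $f\mapsto\nu(f^\sharp)$ on $\R^d$. Away from $0$, it is therefore a multiple $c$ of Lebesgue measure. As $R\to\infty$, the ratio $\#(y\cap[-R,R]^d)/(2R)^d$ tends to $1$ for every $y$, and it is $O(\Theta(\pi y))$. By dominated convergence, $c=1$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{count}}

Put $T=\log H$ and $y=x_\alpha-(\gamma,0)$. The integers to be counted correspond bijectively to the points $p\in y$ such that
$$-\tfrac12<p_i\leq\tfrac12\quad(i\leq k),\qquad 1\leq p_d\leq e^T,\qquad N(p)<\epsilon.$$
Call these points solutions, and fix $0<\eta<\min(1,\epsilon)$. The error terms below are uniform in $\gamma$.

Consider first a solution with $N(p)<\eta$. There is $t\in\Sigma_T$ with $0\leq t_i\leq-\log|p_i|$ for all $i$, and $s=\log p_d$. For $t'$ in the unit cube $t+[0,1]^k\subset\Sigma_{T+k}$, the point $a_{t'}p$ belongs to
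$$D_\eta=\{p'\,:\,|p'_i|\leq e\ (i\leq k),\ e^{-k}\leq p'_d\leq1,\ N(p')\leq\eta\}.$$
By Lemma \ref{mean}, the number of these solutions is at most $(|D_\eta|+o(1))|\Sigma_T|$. Note that $|D_\eta|\to0$ as $\eta\to0$.

For the other solutions, let $f$ be the indicator function of
$$\{p'\,:\,1\leq|p'_i|\leq e\ (i\leq k),\ p'_d>0,\ \eta\leq N(p')<\epsilon\}.$$
Its integral is $2^k(\epsilon-\eta)$. Suppose that $p\in y$ has $p_d>0$ and $\eta\leq N(p)<\epsilon$. Then $f(a_tp)=1$ exactly on the unit cube with lowest vertex $(-\log|p_i|)_{i\leq k}$, and $s=\log p_d+O(1)$ on this cube. So there is a constant $c=c(k,\eta,\epsilon)$ with two properties. If $p$ is a solution, its cube lies in $\Sigma_{T+c}$. If its cube meets $(2,\dots,2)+\Sigma_{T-c}$, then $p$ is a solution. The number of solutions with $N(p)\geq\eta$ thus lies between
$$\int_{\Sigma_{T-c}}(f\circ a_{(2,\dots,2)})^\sharp(a_ty)\,dt\qquad\text{and}\qquad\int_{\Sigma_{T+c}}f^\sharp(a_ty)\,dt.$$
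By Lemma \ref{mean}, both integrals are $(2^k(\epsilon-\eta)+o(1))\,T^k/k!$. Letting $\eta$ tend to $0$ proves the theorem. \qed

\end{document}
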